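\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Dbb}{\mathbb{D}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\newword}[1]{\textsl{#1}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Piecewise-linear Thompson groups]{Higher-dimensional piecewise-linear\\ Thompson groups are not finitely presented}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thompson's group of dyadic piecewise-linear homeomorphisms of the interval is finitely presented. We show that this fails in every dimension $n\ge2$. The group of homeomorphisms of the $n$-cube with dyadic affine pieces and dyadic break hyperplanes is not even finitely generated, its abelianization having infinite rank. Moreover, no finitely presented group of piecewise-linear homeomorphisms of the cube, whatever its coefficients, contains all compactly supported maps with dyadic pieces and dyadic vertices.
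\end{abstract}

\thanks{\emph{2020 Math.~Subj.~Class.}: 20F65; 20J06; 57Q99}

\maketitle

\section{Preliminaries}

Let $\Dbb=\Zbb[1/2]$ and $I=[0,1]$. \newword{Thompson's group} $F$ consists of the increasing piecewise-linear (PL) homeomorphisms of $I$ whose slopes are powers of $2$ and whose breakpoints lie in $\Dbb$~\cite{CFP}. We recall four facts about it:
\begin{enumerate}
\item it is finitely presented, indeed of type $F_\infty$~\cite{BG};
\item $H_k(F;\Zbb)\simeq\Zbb^2$ for every $k\ge1$~\cite{BG};
\item it carries a $2$-cocycle, the \newword{discrete Godbillon--Vey cocycle}, obtained by summing over the breakpoints certain $2\times2$ determinants of logarithms of one-sided slopes~\cite{GS};
\item as Thurston observed, it is conjugate to the group of increasing piecewise integral projective homeomorphisms of $I$~\cite[\S7]{CFP}.
\end{enumerate}

The definition of $F$ carries over to the cube $I^n$. For a subring $B$ of $\Rbb$, let $\Aff(B)=B^n\rtimes\GL_n(B)$. Points of $\Dbb^n$ are \newword{dyadic}, and so are the rational hyperplanes that contain one. The pieces of our maps should clearly lie in $\Aff(\Dbb)$, but the condition on breakpoints has two readings: we may ask the maps to break along dyadic hyperplanes, or we may ask for dyadic vertices and take the generated group. The next observation is the source of all that follows. The \newword{odd denominator} of $p\in\Qbb^n$ is the least positive integer $k$ with $kp\in\Dbb^n$.

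\begin{proposition}\label{denominator}
The group $\Aff(\Dbb)$ preserves odd denominators. For $n\ge2$, every odd positive integer is the odd denominator of a point cut out by $n$ dyadic hyperplanes.
\end{proposition}
\begin{proof}
If $M\in\GL_n(\Dbb)$ and $b\in\Dbb^n$, then $k(Mp+b)\in\Dbb^n$ iff $kp\in\Dbb^n$ (compare~\cite[\S3]{Panti}, where the module spanned by $1$ and the coordinates of $p$ is used as an orbit invariant). For the second statement, intersect $kx_1+x_2=1$ with $x_2=\cdots=x_n=0$.
\end{proof}

Property~(1) has survived many changes in the definition. Stein~\cite{Stein} extended it to other groups of slopes. Brin~\cite{Brin} introduced $n$-dimensional Thompson groups $nV$, which are of type $F_\infty$~\cite{FMWZ}; these rearrange dyadic boxes, and do not act continuously on the cube. For continuous PL maps, Calegari and Rolfsen~\cite{CR} study subgroups of the full PL group of a cube, and Nariman~\cite{Nariman} proves that the identity component of the PL group of a surface is simple. These works leave aside the natural question whether the continuous $n$-dimensional version of $F$ is finitely generated, or finitely presented. We know of no answer in the literature.

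We will show that, for every $n\ge2$, the first reading gives a group that is not finitely generated (Theorem~\ref{generators}). Neither reading gives a finitely presented group, and this cannot be repaired by adding further PL maps (Theorem~\ref{relations}). The obstructions are cocycles made from two known ingredients: the determinant in~(3), due to Ghys and Sergiescu, and Hadwiger's flag invariants from the theory of scissors congruence~\cite{Hadwiger,Sah}. For the homology of groups of discontinuous cut-and-paste maps, and its relation with scissors congruence, see~\cite{KLMMS}.

As to conventions, all PL homeomorphisms preserve orientation and have finitely many affine pieces, and $\PL(I^n)$ is the group of all such homeomorphisms of $I^n$. A \newword{flat} is an affine subspace of $\Rbb^n$, and $\Zbb_{(r)}$ is the ring of rationals with denominator prime to $r$. From now on $n\ge2$.

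\section{Godbillon--Vey cocycles in dimension $n$}

Call a PL homeomorphism of $\Rbb^n$ \newword{elementary} if there is a finite simplicial complex with dyadic vertices such that the map agrees with an element of $\Aff(\Dbb)$ on each simplex and is the identity off the complex. Let $E$ be the group generated by the elementary maps; it is normalized by $\Aff(\Dbb)$. Let $E_n\le\PL(I^n)$ be generated by those supported in the interior of $I^n$. Under either reading, and with or without boundary conditions, an $n$-dimensional version of $F$ contains $E_n$.

\begin{theorem}\label{relations}
No group $H$ with $E_n\le H\le\PL(I^n)$ is finitely presented. More precisely, if $H$ is finitely generated, then $H_2(H;\Rbb)$ has infinite dimension.
\end{theorem}

We first construct a family of $2$-cocycles, and then commuting pairs in $E_n$ that tell them apart.

A \newword{polyhedral $k$-chain} is a finite real linear combination of oriented $k$-simplices in $\Rbb^n$, taken modulo subdivision, with reversal of orientation acting as a change of sign~\cite[Chapter~V]{Whitney}. Such a chain $c$ is a finite sum $\sum_Lc_L$ of components supported on $k$-flats $L$, and has a boundary $\partial c$, with $\partial\partial=0$. A \newword{$k$-flag} is a sequence $L_\bullet=(L_0\subset\cdots\subset L_k)$ of flats with $\dim L_j=j$. Starting from $c$, take its component on $L_k$, then the component on $L_{k-1}$ of the boundary of the result, and so on. We end with a multiple of the point $L_0$, whose coefficient we denote by $\langle c,L_\bullet\rangle$. For a simplex this number is $\pm1$ on the flags spanned by chains of faces, and $0$ on all others. Given a real function $\chi$ on $k$-flags, we can therefore set
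$$
\nu_\chi(c)=\sum_{L_\bullet}\chi(L_\bullet)\langle c,L_\bullet\rangle.
$$

\begin{lemma}\label{hadwiger}
Let $\Acal$ be a group of affine bijections of $\Rbb^n$, and let $\chi$ be $\Acal$-invariant.
\begin{itemize}
\item[(i)] If the PL homeomorphism $g$ has its pieces in $\Acal$, then $\nu_\chi(g_*c)=\nu_\chi(c)$ for every $k$-chain $c$ supported in the domain of $g$.
\item[(ii)] If $k=n-1$ and $\chi$ depends only on $L_0,\ldots,L_{n-2}$, then $\nu_\chi$ vanishes on boundaries.
\end{itemize}
\end{lemma}
\begin{proof}
Taking components and boundaries commutes with affine bijections, so $\nu_\chi$ is $\Acal$-invariant. It is also linear, and we get~(i) by subdividing $c$ until $g$ agrees with an element of $\Acal$ on each simplex. In~(ii), summing first over $L_{n-1}$ shows that $\nu_\chi(c)$ is a linear function of $\partial c$.
\end{proof}

A \newword{step function} is a finite real linear combination of characteristic functions of $n$-simplices, considered almost everywhere. The orientation of $\Rbb^n$ identifies a step function $\varphi$ with an $n$-chain $[\varphi]$. Given two step functions $\varphi,\psi$, choose a triangulation of $\Rbb^n$ on whose $n$-simplices both are constant. For each $(n-1)$-simplex $S$, name the two adjacent $n$-simplices $S^+,S^-$, orient $S$ as a face of $S^+$, and let $\varphi^\pm,\psi^\pm$ be the values on $S^\pm$. The $(n-1)$-chain
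$$
\omega(\varphi,\psi)=\sum_S(\varphi^+\psi^--\varphi^-\psi^+)\,S
$$
depends neither on the naming nor on the triangulation. It is bilinear and antisymmetric, and $g_*\omega(\varphi\circ g,\psi\circ g)=\omega(\varphi,\psi)$ for every PL homeomorphism $g$. This includes the case in which $g\in\PL(I^n)$ and the functions vanish outside $I^n$. Comparing the coefficients of $S$ we get
\begin{equation}\label{leibniz}
\omega(\varphi,\psi)=\partial[\varphi\psi]-\sum_S(\varphi^++\varphi^-)(\psi^+-\psi^-)\,S.
\end{equation}

If $g$ is in $\PL(I^n)$, or is a compactly supported PL homeomorphism of $\Rbb^n$, then $J_g=\log_2\det Dg$ is a step function (extended by $0$ in the first case), and $J_{gh}=J_g\circ h+J_h$. For a function $\chi$ on $(n-1)$-flags, let
$$
c_\chi(g,h)=\nu_\chi\bigl(\omega(J_g\circ h,J_h)\bigr).
$$

\begin{proposition}\label{cocycle}
If $\chi$ is $\Acal$-invariant, then $c_\chi$ is a $2$-cocycle on the group of elements of $\PL(I^n)$ with pieces in $\Acal$.
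\end{proposition}
\begin{proof}
By Lemma~\ref{hadwiger}(i), the bilinear form $b=\nu_\chi\circ\omega$ is invariant under this group. Hence $c_\chi(g,h)+c_\chi(gh,k)$ and $c_\chi(h,k)+c_\chi(g,hk)$ both equal
\[
b(J_g\circ hk,J_h\circ k)+b(J_g\circ hk,J_k)+b(J_h\circ k,J_k).\qedhere
\]
\end{proof}

We now need a supply of maps. Let $\lambda=2^m$ with $m\ge1$, and let $\theta\ge0$ be a compactly supported continuous PL function on $\Rbb^{k-1}$; for $k=1$ this is just a constant. Write points of $\Rbb^k$ as $Y=(x,y)$, with $x\in\Rbb$, and set
$$
u(x,y)=(\lambda-1)\max\Bigl\{0,\min\Bigl\{x,\frac{(\lambda+1)\theta(y)-x}{\lambda}\Bigr\}\Bigr\}.
$$
The \newword{push} determined by $\theta$ and $\lambda$ is the map $p(x,y)=(x+u(x,y),y)$, and $u$ is its \newword{displacement}. On each line $y=\text{const}$, it has slope $\lambda$ on $[0,\theta]$, slope $1/\lambda$ on $[\theta,(\lambda+1)\theta]$, and is the identity elsewhere. So $p$ is a compactly supported PL homeomorphism. Writing $\Sigma_a$ for the closure of $\{0<x<a\theta(y)\}$, we have
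\begin{equation}\label{jacobian}
J_p=m\,(2\cdot\mathbf 1_{\Sigma_1}-\mathbf 1_{\Sigma_{\lambda+1}}).
\end{equation}

Call a continuous function $\theta\ge0$ \newword{tame} if it vanishes off a finite simplicial complex with dyadic vertices, on each of whose simplices it is affine with coefficients in $\Dbb$. Over such a complex, the regions between the graphs of finitely many pointwise ordered functions $\alpha\theta+\beta$, with $\alpha,\beta\in\Dbb$, form a polytopal complex with dyadic vertices, which can be triangulated without new vertices. This gives the following three facts for tame $\theta$.
\begin{itemize}
\item[(T1)] The push is elementary, and $u/N$ is tame for every positive divisor $N$ of $\lambda-1$.
\item[(T2)] For every large integer $M$, the function $\max\{0,\min\{\theta(y),M-|v|\}\}$ of $(y,v)$ is tame. We call it a \newword{cutoff} of $\theta$ in the new variable $v$.
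\item[(T3)] For every large integer $M$, the map
$$
(y,v)\mapsto\bigl(y,\;v+\max\{0,\min\{\theta(y),v+M,(M-v)/2\}\}\bigr)
$$
is elementary. (Its slopes in $v$ are $2$, $1$ and $1/2$.)
\end{itemize}
Given a bound on $|v|$, the maxima in (T2) and (T3) equal $\theta(y)$ as soon as $M$ is large enough.

\begin{lemma}\label{realization}
Let $1\le k<n$, let $p$ be the push of $\Rbb^k$ determined by a tame function, and let $u$ be its displacement. Let $N>0$ divide $\lambda-1$, let $w\in\Zbb^{n-k}$, and define
$$
\tilde g(Y,z)=\bigl(p(Y),\,z+u(Y)w/N\bigr)
$$
on $\Rbb^k\times\Rbb^{n-k}$. For every $R$ there exists $g\in E$ that agrees with $\tilde g$ where $|z|\le R$ and is the identity off $\supp u\times\Rbb^{n-k}$.
\end{lemma}
\begin{proof}
After an integral change of the coordinates $z$, we have $w=(w_1,0,\ldots,0)$ with $w_1\ge0$. The map $\tilde g$ is the shear $z_1\mapsto z_1+w_1u(Y)/N$ followed by $p\times\mathrm{id}$. For the shear, cut off the tame function $w_1u/N$ in $z_2,\ldots,z_{n-k}$ and use~(T3) with $v=z_1$. For $p\times\mathrm{id}$, cut off $\theta$ in all the coordinates $z$ and use~(T1). The resulting elementary maps are the identity off $\supp u\times\Rbb^{n-k}$, and they agree with the two factors on any prescribed bounded range of $z$. Let $g$ be their product.
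\end{proof}

Let $r_0,\ldots,r_{n-2}$ be distinct primes greater than $n+5$, and let $\Ocal_j\subset\Rbb$ be a local ring of residue characteristic $r_j$. Thus $\Ocal_j\cap\Qbb=\Zbb_{(r_j)}$. A flat is \newword{$j$-empty} if it has no point with all coordinates in $\Ocal_j$. Define a function on $(n-1)$-flags by
\begin{equation}\label{chi}
\chi(L_\bullet)=\begin{cases}
1,&\text{if $L_j$ is $j$-empty for every $0\le j\le n-2$;}\\
0,&\text{otherwise.}
\end{cases}
\end{equation}
It is invariant under $\Aff(B)$ for every ring $B$ contained in all the $\Ocal_j$, in particular for $B=\Dbb$.

\begin{proposition}\label{pair}
There exist commuting $g,h\in E_n$ with $c_\chi(g,h)\ne c_\chi(h,g)$.
\end{proposition}
\begin{proof}
It suffices to find $g,h\in E$. Indeed, conjugation by a suitable contracting homothety in $\Aff(\Dbb)$ takes them into $E_n$ and does not change the values of $c_\chi$.

Put $d=n-1$, and write points of $\Rbb^n$ as $(Y,v)$, with $Y=(x,y)\in\Rbb^d$. Let $\Delta$ be the simplex in the hyperplane $x=0$ of $\Rbb^d$ whose vertices $Q_0,\ldots,Q_{d-1}$ are the $d-1$ unit vectors in the $y$ directions and minus their sum; for $d=1$ it is the origin. Let $\theta$ be $1$ at the origin, $0$ off $\Delta$, and affine on the cones from the origin over the facets of $\Delta$. These cones are unimodular, so $\theta$ is tame. The set $\Sigma_a$ is the simplex with base $\Delta$ and apex $(a,0)$. Let $Q_d$ be the apex of $\Sigma_1$.

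The simplex $\Sigma_1$ has determinant $\pm d$, which is prime to each $r_j$. By the Chinese Remainder Theorem there is an affine function $\ell$ on $\Rbb^d$, with integer coefficients, such that
\begin{align*}
\ell(Q_0)&\equiv0, & \ell(Q_i)&\equiv3\ \ (i>0) &&\pmod{r_0},\\
\ell(Q_i)&\equiv3\ \ (i\le j), & \ell(Q_i)&\equiv4\ \ (i>j) &&\pmod{r_j},\quad 1\le j\le d-1.
\end{align*}
Let $N=r_0\cdots r_{d-1}$, choose $\lambda=2^m\equiv1\pmod N$ with $m\ge1$, and set
$$
t=Nv+\ell(Y).
$$
Let $p$ be the push of $\Rbb^d$ determined by $\theta$, and let $f$ be the push of $\Rbb$ determined by the constant $1$. In the real coordinates $(Y,t)$, define the commuting maps
$$
\tilde g=p\times\mathrm{id},\qquad \tilde h=\mathrm{id}\times f.
$$

Both have the form considered in Lemma~\ref{realization}. For $\tilde g$ use the coordinates $(Y,v)$, with $k=d$ and with $-w$ the coefficient of $x$ in $\ell$. For $\tilde h$, note that $\ell$ is nonconstant modulo every $r_j$, so the linear part of $t$ is primitive. Hence $t$ is the first coordinate of a system $(t,z)$ obtained from the original one by an element of $\Aff(\Zbb)$. In this system the unit vector in the $v$ direction is $(N,w)$, for some $w\in\Zbb^{n-1}$, and $\tilde h(t,z)=\bigl(f(t),z+(f(t)-t)w/N\bigr)$.

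The slab $W=\{0\le t\le\lambda+1\}$ meets $\supp p\times\Rbb$ in a compact set. So the lemma provides $g\in E$ that agrees with $\tilde g$ on a neighborhood of $W$. This $g$ preserves $W$ and its complement. Since $\tilde h$ is the identity on the complement, $g$ commutes with $\tilde h$. The lemma also provides $h\in E$ that agrees with $\tilde h$ on a neighborhood of the compact set $\supp g$. Then $hgh^{-1}=\tilde hg\tilde h^{-1}=g$.

Near $\supp g$ we have $J_h=\log_2f'(t)$. The latter function is $g$-invariant, because it vanishes off $W$ and $g$ preserves $t$ on $W$. Thus $J_h\circ g=J_h$, and $J_{gh}=J_{hg}$ gives $J_g\circ h=J_g$. It follows that
$$
c_\chi(g,h)-c_\chi(h,g)=2\nu_\chi\bigl(\omega(J_g,J_h)\bigr).
$$
We evaluate this using~\eqref{leibniz}, whose first term contributes nothing by Lemma~\ref{hadwiger}(ii). Near $\supp g$, the function $J_h$ jumps only across the hyperplanes $K_s=\{t=s\}$ with $s=0,1,\lambda+1$, and the jumps are $m,-2m,m$. On both sides of these hyperplanes $J_g=J_p(Y)$. Let $\Sigma_{a,s}$ be the oriented simplex in $K_s$ that projects to $\Sigma_a$. By~\eqref{jacobian}, we will obtain
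$$
c_\chi(g,h)-c_\chi(h,g)=\pm4m^2
$$
as soon as we prove the following.

\smallskip
\noindent\emph{Claim.} There is a sign $\varepsilon$ such that, for $a\in\{1,\lambda+1\}$, the number $\nu_\chi(\Sigma_{a,s})$ equals $\varepsilon$ if $s=0$, and vanishes if $s\in\{1,\lambda+1\}$.

\smallskip
\noindent\emph{Proof of Claim.} Modulo every $r_j$, the three values of $s$ are $0,1,2$. Let $S$ be a face of $\Sigma_a$, and let $L\subseteq K_s$ be the flat spanned by its lift. We make two remarks.
\begin{itemize}
\item[(a)] If $\ell$ takes different values modulo $r_j$ at two vertices of $S$, then $L$ is not $j$-empty. Indeed, the line through these vertices contains a point $Y\in\Zbb_{(r_j)}^d$ with $\ell(Y)=s$, and $(Y,0)\in L$.
\item[(b)] If $S\subseteq\Delta$ and $\ell\equiv3\pmod{r_j}$ at all vertices of $S$, then $L$ is $j$-empty. Indeed, if $(Y,v)\in L\cap\Ocal_j^n$, then the barycentric coordinates of $Y$ in $\Sigma_1$ lie in $\Ocal_j$. Hence $s=Nv+\ell(Y)=3$ in the residue field, which is false.
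\end{itemize}
Consider a flag of faces of $\Sigma_{a,s}$ on which $\chi=1$, and assume $d\ge2$. Modulo $r_{d-1}$, the function $\ell$ is $3$ at the vertices of $\Delta$ and at the origin, so it is $3+a\in\{4,5\}$ at the apex of $\Sigma_a$. By (a) and~(b), the lift of $\Delta$ is the only facet that spans a $(d-1)$-empty flat. In the same way, for $j=d-2,\ldots,1$, the only facet of $\langle Q_0,\ldots,Q_{j+1}\rangle$ whose lift spans a $j$-empty flat is $\langle Q_0,\ldots,Q_j\rangle$.

So $L_1,\ldots,L_d$ are uniquely determined, which is also trivially true for $d=1$. The edge spanning $L_1$ lies over a segment $\langle Q_0,Q\rangle$, where $Q=Q_1$ if $d\ge2$, and $Q$ is the apex of $\Sigma_a$ if $d=1$. Modulo $r_0$ we have $\ell(Q_0)=0$ and $\ell(Q)\in\{3,6\}$. The lift of an integer point $Y$ has $v=(s-\ell(Y))/N$, so it is $0$-empty iff $\ell(Y)\not\equiv s\pmod{r_0}$. Therefore the lift of $Q$ is always $0$-empty, and that of $Q_0$ is $0$-empty iff $s\ne0$. The two endpoints carry opposite signs. They cancel for $s\ne0$, and leave a single term $\pm1$ for $s=0$. Its sign does not depend on $a$, since $\Sigma_1$ and $\Sigma_{\lambda+1}$ lie on the same side of their common base.
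\end{proof}

\begin{proof}[Proof of Theorem~\ref{relations}]
A finitely presented group has finite-dimensional second homology, so it is enough to prove the second statement. Fix a finite symmetric generating set of $H$, and let $B\subset\Rbb$ be the ring generated by $1/2$ and the coefficients of the pieces of the generators. All elements of $H$ have their pieces in $\Aff(B)$.

Only finitely many primes are invertible in $B$. Indeed, by the Nullstellensatz $B\otimes\Qbb$ maps onto a number field, and the image of $B$ lies in the ring of integers of that field with a single rational integer inverted. For each remaining prime $r$, localizing $B$ at a maximal ideal containing $r$ gives a local subring of $\Rbb$, of residue characteristic $r$, that contains $B$. Hence every choice of $n-1$ distinct large primes yields, via~\eqref{chi} and Proposition~\ref{cocycle}, a cocycle $c_\chi$ on $H$. Proposition~\ref{pair} yields a $2$-cycle $z=[g|h]-[h|g]$ in the bar complex of $H$ with $c_\chi(z)\ne0$.

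The chains $\omega(J_g\circ h,J_h)$ and $\omega(J_h\circ g,J_g)$ pair nontrivially with finitely many flags, and in each of these $L_0$ is a rational point. Such a point is not $0$-empty once $r_0$ is large. Thus $z$ is annihilated by all cocycles built from sufficiently large primes. We can then choose inductively cocycles $c_1,c_2,\ldots$ and cycles $z_1,z_2,\ldots$ such that $c_i(z_i)\ne0$ and $c_i(z_j)=0$ for $j<i$. The homology classes of the $z_i$ are linearly independent.
\end{proof}

\section{Generators, manifolds and projective maps}

We turn to the first reading of the definition. Let $G_n$ be the set of $g\in\PL(I^n)$ for which there are finitely many dyadic hyperplanes that cut $I^n$ into cells on each of which $g$ agrees with an element of $\Aff(\Dbb)$. Since $\Aff(\Dbb)$ permutes the dyadic hyperplanes, $G_n$ is a group. It contains $E_n$, and the same definition in dimension $1$ gives $F$.

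\begin{theorem}\label{generators}
The abelianization of $G_n$ has infinite rank; in particular, $G_n$ is not finitely generated. The same holds for every subgroup of $\PL(I^n)$ that has all its pieces in $\Aff(\Dbb)$ and contains the elements of $G_n$ supported in the interior of $I^n$.
\end{theorem}
\begin{proof}
For every $\Aff(\Dbb)$-invariant function $\chi$ on $n$-flags, Lemma~\ref{hadwiger}(i) and the chain rule show that
$$
\delta_\chi(g)=\nu_\chi([J_g])
$$
is a homomorphism to $\Rbb$ on the groups in the statement.

Use coordinates $(x,y_0,\ldots,y_{n-2})$. Let $q=2^k-1$, with $k\ge5$ odd. Then $3\nmid q$, and $3$ is not congruent modulo $q$ to any of the numbers $\pm2^i$. Choose distinct odd primes $r_0,\ldots,r_{n-3}$ not dividing $q$; there are none to choose if $n=2$. Consider the flats
$$
\Lambda=\{x=0,\ y_{n-2}=3/q\}\subset\Pi_0=\{x=0\}.
$$
Let $\chi(L_\bullet)=1$ if both of the following hold, and $\chi(L_\bullet)=0$ otherwise:
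\begin{itemize}
\item[(a)] the pair $(L_{n-2},L_{n-1})$ is in the $\Aff(\Dbb)$-orbit of $(\Lambda,\Pi_0)$;
\item[(b)] $L_j\cap\Zbb_{(r_j)}^n=\emptyset$ for every $0\le j\le n-3$.
\end{itemize}
We look for a push on which $\delta_\chi$ does not vanish.

For $0\le j\le n-2$, let $P_j\in\Lambda$ be the point with $y_i=0$ for $i<j$ and $y_i=1/r_i$ for $j\le i\le n-3$. These points affinely span $\Lambda$, and form a linear basis of $\Pi_0$. Choose a dyadic point $P\in\Pi_0$ such that $-P$ is a strictly positive combination of the $P_j$. The simplex $\Delta=\langle P_0,\ldots,P_{n-2},P\rangle$ then has the origin in its relative interior. Let $\theta$ be $1$ at the origin, $0$ off $\Delta$, and affine on the cones from the origin over the facets of $\Delta$. Its coefficients are rational, so we can choose $\lambda=2^m>1$ such that $\lambda\equiv1\pmod3$ and $(\lambda-1)\theta$ has coefficients in $\Dbb$.

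The push $p$ determined by $\theta$ and $\lambda$ has its pieces in $\Aff(\Dbb)$. Its support is a union of $n$-simplices on which it is affine, each having two dyadic vertices on the $x$-axis. Every facet of such a simplex has a dyadic vertex, and hence spans a dyadic hyperplane. So a homothety in $\Aff(\Dbb)$ conjugates $p$ to an element $g\in G_n$ supported in the interior of the cube. By~\eqref{jacobian},
$$
\delta_\chi(g)=m\bigl(2\nu_\chi(\Sigma_1)-\nu_\chi(\Sigma_{\lambda+1})\bigr),
$$
where $\Sigma_a$ is the simplex with base $\Delta$ and apex $(a,0)$.

Let $a\in\{1,\lambda+1\}$, and consider a flag of faces of $\Sigma_a$ on which $\chi=1$. By~(a), the flat $L_{n-2}$ has no dyadic points. It thus contains neither $P$ nor the apex, and must be $\Lambda$. For $j=n-3,\ldots,0$, the face $\langle P_0,\ldots,P_j\rangle$ lies in the hyperplane $y_j=1/r_j$, while every other facet of $\langle P_0,\ldots,P_{j+1}\rangle$ contains the point $P_{j+1}\in\Zbb_{(r_j)}^n$. So there is exactly one choice of $L_0,\ldots,L_{n-3}$ satisfying~(b).

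The hyperplane $L_{n-1}$ is either $\Pi_0$ or the hyperplane $\Pi_a$ through $\Lambda$ and the apex. We rule out the latter. On $\Pi_a$ there is an affine function $\tau$ with
$$
(x,y_{n-2})=(a-qa\tau,\,3\tau),
$$
and $\Lambda$ is given by $\tau=1/q$. Since $qa$ is prime to $3$, the values of $\tau$ at the dyadic points of $\Pi_a$ are exactly the elements of $\Dbb$. Suppose that $\alpha\in\Aff(\Dbb)$ takes $(\Lambda,\Pi_a)$ to $(\Lambda,\Pi_0)$. The restriction of $y_{n-2}\circ\alpha$ to $\Pi_a$ is constant on $\Lambda$, so it has the form $\beta\tau+\gamma$. It also maps the dyadic points of $\Pi_a$ onto $\Dbb$, whence $\gamma\in\Dbb$ and $\beta=\pm2^i$. Evaluating on $\Lambda$ gives $3=\pm2^i+q\gamma$, contrary to the choice of $q$.

Therefore a single flag contributes to $\nu_\chi(\Sigma_a)$. The flag and its sign are the same for both values of $a$, and $\delta_\chi(g)=\pm m\ne0$.

Finally, every rational point of $\Lambda$ has odd denominator divisible by $q$. By Proposition~\ref{denominator}, any given element of $G_n$ is in the kernel of $\delta_\chi$ for all large $q$. We can thus choose homomorphisms $\delta_i$ and elements $g_i$ with $\delta_i(g_i)\ne0$ and $\delta_i(g_j)=0$ for $j<i$. The $g_i$ are then independent in the abelianization.
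\end{proof}

By condition~(a), these homomorphisms vanish on every element of $G_n$ that is affine on the simplices of a triangulation with dyadic vertices. Such elements therefore generate a subgroup of infinite index, and the two readings, which agree in dimension $1$, differ in all higher dimensions.

Thompson's group $T$ acts on the circle, and one may hope for a finitely presented analog acting on a torus or on a sphere. The cocycles $c_\chi$ are local, so they obstruct this as well.

\begin{proposition}
Let $X$ be a compact oriented PL $n$-manifold, and let $E_n$ act on $X$ through a PL embedding of $I^n$. No finitely presented group of PL homeomorphisms of $X$ contains $E_n$.
\end{proposition}
\begin{proof}
Orient $X$ compatibly with the embedding. Triangulate $X$ so that the embedding is affine over some $n$-simplex $\sigma_0$ in its image. Give each $n$-simplex an orientation-preserving affine chart in $\Rbb^n$, using the given coordinates on $\sigma_0$. For each pair of $n$-simplices with a common facet, choose an affine bijection of $\Rbb^n$ that matches the two images of that facet.

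Let $H\ge E_n$ be finitely generated. Let $B$ be generated by $1/2$, the coefficients of these bijections and their inverses, and the coefficients, in the charts, of the pieces of a finite symmetric generating set of $H$. For an $\Aff(B)$-invariant $\chi$, define $\nu_\chi$ on the $(n-1)$-chains of $X$ by cutting them into parts contained in $n$-simplices and using the charts. On a common facet the two charts give the same value. Define $J_g$ by means of the charts too; the chain rule is unaffected. Lemma~\ref{hadwiger}(i) and Proposition~\ref{cocycle} now hold with the same proofs. The pairs in Proposition~\ref{pair} can be supported in the interior of $\sigma_0$, and the proof of Theorem~\ref{relations} shows that $H_2(H;\Rbb)$ has infinite dimension.
\end{proof}

We close with two limits of the method. First, it says nothing about the piecewise integral projective groups of~\cite[\S7]{CFP}, which generalize property~(4) of \S1: the group $\GL_{n+1}(\Zbb)$ is transitive on rational projective flags, so all invariant functions $\chi$ on them are constant. Second, we have not decided whether the subgroup of $G_n$ generated by the maps with dyadic vertices is finitely generated. By Theorem~\ref{relations}, if it is, then its second homology has infinite rank.

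\begin{thebibliography}{99}

\bibitem{Brin}
M.~G. Brin, Higher dimensional Thompson groups, \emph{Geom. Dedicata} 108 (2004), 163--192.

\bibitem{BG}
K.~S. Brown and R.~Geoghegan, An infinite-dimensional torsion-free $FP_\infty$ group, \emph{Invent. Math.} 77 (1984), 367--381.

\bibitem{CR}
D.~Calegari and D.~Rolfsen, Groups of PL homeomorphisms of cubes, \emph{Ann. Fac. Sci. Toulouse Math.} (6) 24 (2015), 1261--1292.

\bibitem{CFP}
J.~W. Cannon, W.~J. Floyd and W.~R. Parry, Introductory notes on Richard Thompson's groups, \emph{Enseign. Math.} (2) 42 (1996), 215--256.

\bibitem{FMWZ}
M.~G. Fluch, M.~Marschler, S.~Witzel and M.~C.~B. Zaremsky, The Brin--Thompson groups $sV$ are of type $F_\infty$, \emph{Pacific J. Math.} 266 (2013), 283--295.

\bibitem{GS}
\'E.~Ghys and V.~Sergiescu, Sur un groupe remarquable de diff\'eomorphismes du cercle, \emph{Comment. Math. Helv.} 62 (1987), 185--239.

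\bibitem{Hadwiger}
H.~Hadwiger, \emph{Vorlesungen \"uber Inhalt, Oberfl\"ache und Isoperimetrie}, Springer, 1957.

\bibitem{KLMMS}
A.~Kupers, E.~Lemann, C.~Malkiewich, J.~Miller and R.~J. Sroka, Scissors automorphism groups and their homology, preprint, 2024.

\bibitem{Nariman}
S.~Nariman, PL homeomorphisms of surfaces and codimension $2$ PL foliations, \emph{Compos. Math.} 160 (2024).

\bibitem{Panti}
G.~Panti, Multidimensional continued fractions and a Minkowski function, \emph{Monatsh. Math.} 154 (2008), 247--264.

\bibitem{Sah}
C.~H. Sah, \emph{Hilbert's third problem: scissors congruence}, Pitman, 1979.

\bibitem{Stein}
M.~Stein, Groups of piecewise linear homeomorphisms, \emph{Trans. Amer. Math. Soc.} 332 (1992), 477--514.

\bibitem{Whitney}
H.~Whitney, \emph{Geometric integration theory}, Princeton University Press, 1957.

\end{thebibliography}

\end{document}
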